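\documentclass[leqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem*{BandLemma}{Band Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem*{Notation}{Notation}
\newtheorem*{Question}{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ts}{\widetilde s}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}

\title[Scalar curvatures of complete metrics]{The prescribed scalar curvature problem for complete metrics on open manifolds}
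\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smooth functions that occur as scalar curvatures of complete metrics on a connected, non-compact manifold of dimension $m\ge3$. Whether a function occurs depends only on its sign, on the whole manifold and near each end. This extends the trichotomy of Kazdan and Warner to all open manifolds, with no restriction on the topology. For instance, if there is a complete metric of uniformly positive scalar curvature, then every smooth function occurs. We also study the problem within a conformal class, allowing composition with a diffeomorphism. A function that changes sign near each end is realized by a complete metric in every conformal class. On hyperbolic space, a function is realized if and only if it is negative somewhere outside each compact set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, I: scalar curvatures of complete metrics}

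The problem of describing the scalar curvatures of the metrics on a given manifold was solved fifty years ago for closed manifolds. For complete metrics on open manifolds only special cases have been understood. Throughout, an \emph{open} manifold $M$ is connected, non-compact, without boundary and of dimension $m\ge3$. Given $\ts\in C^\infty(M)$ and a background metric $g$ with scalar curvature $s$, one can follow Kazdan and Warner and ask for
\begin{itemize}
\item[(A)] a complete metric with scalar curvature $\ts$;
\item[(B)] a complete metric conformal to $g$ with scalar curvature $\ts\circ\phi$, for some diffeomorphism $\phi$ of $M$;
\item[(C)] a complete metric conformal to $g$ with scalar curvature $\ts$.
\end{itemize}
A solution of (C) solves (B), and a solution of (B) solves (A) after being pushed forward by $\phi$. The metric $u^{\frac4{m-2}}g$ has scalar curvature $k$ exactly when $u>0$ satisfies the Yamabe equation
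\begin{equation}\label{yamabe}
-c_m\Delta u+su=k\,u^{\sigma},\qquad c_m=\frac{4(m-1)}{m-2},\quad \sigma=\frac{m+2}{m-2}.
\end{equation}

We recall three results that frame ours. The first is the model for any answer to (A).

\begin{Theorem}[\cite{KW2,KW3}]\label{teo_KW}
On a closed, connected manifold of dimension $m\ge3$, the set of scalar curvatures is one of the following: all smooth functions; the functions that are negative somewhere, together with $0$; the functions that are negative somewhere. The first case occurs if and only if there is a metric of positive scalar curvature.
\end{Theorem}

The same authors saw that, on an open manifold, the difficulty lies in completeness.

\begin{Theorem}[\cite{KW1,KW2,KW3}]\label{teo_KWopen}
If an open manifold embeds as an open subset of a closed one, then every smooth function on it is the scalar curvature of a possibly incomplete metric. A smooth function $K$ on $\R^2$ is the curvature of a complete metric if and only if $\liminf_{x\to\infty}K\le0$.
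\end{Theorem}

For $m\ge3$, Bland and Kalka \cite{BK} solved (A) when $\ts$ is a negative constant, and Leung \cite{Leung} studied it on manifolds with product ends. Lohkamp \cite{Lohkamp} showed that any function below $s$ is a scalar curvature up to an arbitrarily small error. In the other direction, Gromov and Lawson \cite{GL} found obstructions to complete metrics of positive, or uniformly positive, scalar curvature. We know of no classification comparable to Theorem \ref{teo_KW}.

Most of the literature concerns (C), on manifolds close to $\R^m$ or to the hyperbolic space $\HH^m$ and under growth conditions on $\ts$; see \cite{Ni,AM,Jin,RRV}. Bianchini, Mari and Rigoli replaced the curvature assumptions on $M$ by spectral ones, and allowed $\ts$ to change sign. One of their results reads as follows.

\begin{Theorem}[\cite{BMR}, Theorem 1.6]\label{teo_BMR}
Let $(M,g)$ be non-parabolic, and assume that $-c_m\Delta+s$ has a positive Green function. Suppose that outside a compact set $\ts$ is non-positive and comparable to $s$. If the positive part of $\ts$ is small enough, then $\ts$ is the scalar curvature of a conformal metric uniformly equivalent to $g$.
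\end{Theorem}

The obstacle stressed in \cite{BMR} is that \eqref{yamabe} has neither a comparison principle nor uniform estimates where $k>0$. For this reason the positive part of $\ts$ has compact support in the main results there. That paper ends with the conjecture that (C) is solvable on $\HH^m$ whenever $\ts$ grows at most quadratically.

Here we solve (A) on every open manifold, and (B) for sign-changing functions in every conformal class. We do not solve (C).

\begin{Notation}
Fix an exhaustion of $M$ by compact, connected, smooth domains $K_i\subset\operatorname{int}K_{i+1}$ such that no component of $M\setminus K_i$ is relatively compact. These finitely many components are the \emph{tails} of level $i\ge1$. An \emph{end} is a decreasing sequence of tails, one of each level. For $f\in C^0(M)$ we set
\begin{align*}
\mathcal N(f)&=\{\text{ends having a tail $U$ with } \textstyle\inf_Uf\ge0\},\\
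\mathcal P(f)&=\{\text{ends having a tail $U$ with } \textstyle\inf_Uf>0\}.
\end{align*}
These sets do not depend on the exhaustion.
\end{Notation}

\begin{Theorem}\label{teo_main}
Let $M$ be an open manifold and let $\ts\in C^\infty(M)$. Suppose that $M$ has a complete metric whose scalar curvature $s$ satisfies
\begin{itemize}
\item[$i)$] $\mathcal N(\ts)\subset\mathcal N(s)$;
\item[$ii)$] $\mathcal P(\ts)\subset\mathcal P(s)$;
\item[$iii)$] if $\ts\ge0$ on $M$, then $s\ge0$ on $M$ and $s\not\equiv0$.
\end{itemize}
Then $\ts$ is the scalar curvature of a complete metric on $M$.
\end{Theorem}

For $\ts\not\equiv0$ the hypothesis is also necessary, since one can take $s=\ts$. Hence the solvability of (A) depends only on the sets $\mathcal N(\ts)$ and $\mathcal P(\ts)$, and on whether $\ts$ is somewhere negative, identically zero, or neither. As in Theorem \ref{teo_KW}, the problem is reduced to the existence of metrics of positive scalar curvature, now complete and with positivity required on $M$ or near given ends. For one end the answer is a finite list.

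\begin{Corollary}\label{cor_oneend}
Let $M$ be an open manifold with one end. Every smooth function that is negative somewhere outside each compact set is the scalar curvature of a complete metric. Any other $\ts\in C^\infty(M)$ falls in one row of the following table, where $\ell=\liminf_{x\to\infty}\ts$. It is the scalar curvature of a complete metric if and only if $M$ has a complete metric as in the right column.
\begin{center}
\begin{tabular}{l|l}
$\ts$ somewhere negative, $\ell=0$ & $s\ge0$ outside a compact set\\
$\ts$ somewhere negative, $\ell>0$ & $s\ge1$ outside a compact set\\
$\ts\ge0$, $\ts\not\equiv0$, $\ell=0$ & $s>0$\\
$\ts\ge0$, $\ell>0$ & $s\ge1$\\
$\ts\equiv0$ & $s>0$, or $\Ric\equiv0$
\end{tabular}
\end{center}
\end{Corollary}

\begin{Corollary}\label{cor_all}
On an open manifold with any number of ends, every smooth function is the scalar curvature of a complete metric if and only if there is a complete metric with $s\ge1$.
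\end{Corollary}

\begin{Example}
Corollary \ref{cor_all} applies to $\R^m$, which has a metric with $s\ge1$ and a cylindrical end. By \cite{CJJ} it applies to any product of three connected non-compact manifolds. An open orientable $3$-manifold satisfies its hypothesis exactly when it is a possibly infinite connected sum of spherical space forms and copies of $S^2\times S^1$; see \cite{Gromov4,Wang,BGS}.

The manifold $\R^2\times T^{m-2}$ has a complete metric with $s>0$. It has none with $s\ge1$ outside a compact set, because torical bands with $s\ge1$ have bounded width \cite{Gromov18,Zeidler}. Its complete metrics therefore realize exactly the functions with $\liminf_{x\to\infty}\ts\le0$, which is the condition of Theorem \ref{teo_KWopen} for the plane.
\end{Example}

We turn to (B). The next theorem makes no spectral or topological assumption, and imposes no smallness or growth condition on $\ts$.

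\begin{Theorem}\label{teo_conformal}
Let $(M,g)$ be an open Riemannian manifold and let $\ts\in C^\infty(M)$.
\begin{itemize}
\item[$(I)$] If $\inf_U\ts<0\le\sup_U\ts$ for every tail $U$, then {\rm(B)} has a solution.
\item[$(II)$] Let $g$ be complete. Suppose that $s\to0$ at infinity and $\ts$ takes both signs on every tail, or that $s$ is bounded and $\ts$ takes two fixed values $\pm c\ne0$ on every tail. Then {\rm(B)} has a solution uniformly equivalent to $g$.
\end{itemize}
\end{Theorem}

On $\R^m$, the condition in $(I)$ is also necessary for (B) to be solvable in every conformal class; see Remark \ref{rem_sharp}. For hyperbolic space the answer is complete.

\begin{Corollary}\label{cor_hyp}
On $\HH^m$, problem {\rm(B)} has a solution if and only if $\ts$ is negative somewhere outside each compact set.
\end{Corollary}

The necessity is classical potential theory, and shows that the conjecture in \cite{BMR} needs a sign condition. The corollary says that, up to a diffeomorphism, this condition is the only obstruction.

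\section{Introduction, II: the general existence theorems}

The results above rest on two theorems that hold on any open Riemannian manifold, complete or not. Their hypotheses compare $s$ with the values that $\ts$ takes further and further out. We call a positive continuous function on $M$ a \emph{gauge}.

\begin{Definition}
Let $a<b$ be continuous functions on $M$, where $a\equiv-\infty$ and $b\equiv+\infty$ are allowed. We say that $\ts$ \emph{visits} $(a,b)$ if
\begin{itemize}
\item[-] the interval $(a(x),b(x))$ meets $\ts(M)$ for every $x\in M$, and
\item[-] for each tail $U$, it meets $\ts(U)$ for all $x\in U$ outside a compact subset of $M$.
\end{itemize}
\end{Definition}

\begin{Theorem}\label{teo_onesided}
Let $(M,g)$ be open, and suppose that $\ts\in C^\infty(M)$ visits $(-\infty,s)$. For every gauge $\eps$ there are a diffeomorphism $\phi$ and a metric $\widetilde g$ with scalar curvature $\ts\circ\phi$ such that $|\widetilde g-g|\le\eps$.
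\end{Theorem}

\begin{Theorem}\label{teo_twosided}
Let $(M,g)$ be open, and suppose that $\ts\in C^\infty(M)$ visits both $(-\infty,s)$ and $(s,+\infty)$. For every gauge $\eps$ there are a diffeomorphism $\phi$ and a smooth $u>0$ with $|u-1|\le\eps$ such that $u^{\frac4{m-2}}g$ has scalar curvature $\ts\circ\phi$.
\end{Theorem}

On a closed manifold, Kazdan and Warner \cite{KW3} approximate $s$ by $\ts\circ\phi$ in $L^p$ and then apply the inverse function theorem. We keep their use of diffeomorphisms. On an arbitrary open manifold, however, the linearization of \eqref{yamabe} has no usable inverse. We replace that step by an argument in three parts.
\begin{itemize}
\item[(1)] We fill most of $M$ with small cubes. A locally bounded error with small mean on each cube can be absorbed by a conformal factor (Lemma \ref{lem_corrector}).
\item[(2)] In each cube we introduce a real parameter that controls the mean of the difference between the background curvature and the prescribed one. For Theorem \ref{teo_twosided} it is the proportion in which $\phi$ mixes two values of $\ts$. For Theorem \ref{teo_onesided} it is the amplitude of a fast oscillation of the metric.
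\item[(3)] We make each parameter depend on the mean of the unknown $u-1$ on its cube. This adds a large coercive term to \eqref{yamabe}, which restores the maximum principle whatever the sign of $\ts$. A fixed point theorem then gives an exact solution (Proposition \ref{prop_feedback}).
\end{itemize}
That scalar curvature can be lowered by a $C^0$-small deformation is Lohkamp's discovery \cite{Lohkamp}. The oscillations we use for this purpose are familiar from the high-frequency limit in general relativity \cite{Burnett}.

To treat functions that tend to $+\infty$ we need one more ingredient.

\begin{Proposition}\label{prop_growth}
Let $(M,g)$ be complete and let $U$ be a tail with $\inf_Us>0$. There is a complete metric, equal to $g$ outside $U$ and on any prescribed compact set, whose scalar curvature is positive on $U$ and tends to $+\infty$ as $x$ diverges in $U$.
\end{Proposition}

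This is akin to the passage from a quadratic lower bound on $s$ to a uniform one, conjectured by Gromov \cite{Gromov4} and studied in \cite{BGS,Chen,WZ1,WZ2}. We use it only as a tool. Our proof combines the regularized Jang equation of Schoen and Yau \cite{SY} with the weights of Gromov's $\mu$-bubbles.

Section \ref{sec_prelim} contains the linear estimate, and Section \ref{sec_rearr} the construction of diffeomorphisms. Theorems \ref{teo_onesided} and \ref{teo_twosided} are proved in Section \ref{sec_proofs}, and the results of the first Introduction in Section \ref{sec_geom}. The Appendix proves Proposition \ref{prop_growth}.

\section{Preliminaries}\label{sec_prelim}

Fix $(M,g)$, a locally finite cover $\{\Omega_j\}$ by small smooth balls with compact closure, and a partition of unity $\{\pi_j\}$ with $\pi_j\in C^\infty_c(\Omega_j)$. Norms, derivatives and volumes refer to $g$ unless otherwise stated.

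\begin{Lemma}\label{lem_small}
For every gauge $\theta$ there is a smooth $y>0$ with $y+|\nabla y|+|\nabla^2y|\le\theta$. Consequently, there are conformal factors larger than any given gauge for which the absolute value of the new scalar curvature is less than any given gauge.
\end{Lemma}

\begin{proof}
Take $y=\sum_j\eps_j\pi_j$ with $\eps_j>0$ small. The scalar curvature of $y^{-2}g$ is
\begin{equation}\label{ycurv}
y^2s+2(m-1)\,y\Delta y-m(m-1)|\nabla y|^2,
\end{equation}
which gives the second statement.
\end{proof}

In particular, every conformal class contains a complete metric.

We shall use the method of sub- and supersolutions for equations $-c_m\Delta v=\Psi(x,v)$, with $\Psi$ continuous and locally Lipschitz in $v$. If $v_-\le v_+$ are a subsolution and a supersolution in $W^{2,p}_\loc(M)$, $p>m$, then there is a solution in $W^{2,p}_\loc(M)$ between them. It is obtained by monotone iteration along an exhaustion.

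For another smooth metric $g'$, write
$$
\Delta_{g'}v=(g')^{ik}\nabla^2_{ik}v+\langle X,\nabla v\rangle,\qquad d(g',g)=|g'-g|+|X|.
$$
Thus $d(g',g)$ is a function on $M$. A \emph{grid} is a locally finite family $\{C_l\}$ of pairwise disjoint, smoothly embedded closed cubes. It is \emph{subordinate} to a cover if each cube lies in a member of the cover. We denote by $[E]_l$ the mean of a function $E$ on $C_l$.

\begin{Lemma}\label{lem_corrector}
Let $B,\theta$ be gauges, let $\mathcal O$ be an open cover of $M$, and let $p>m$. There exist a gauge $\kappa\le\frac12$, a grid $\{C_l\}$ subordinate to $\mathcal O$ and numbers $\eps_l>0$ with the following property. If $g'$ is a smooth metric and $E$ is a measurable function such that
$$
d(g',g)\le\kappa,\qquad |E|\le B,\qquad \big|[E]_l\big|\le\eps_l\ \text{ for all }l,
$$
then there is $z\in W^{2,p}_\loc(M)$ with $|z|+|c_m\Delta_{g'}z+E|\le\theta$ almost everywhere.
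\end{Lemma}

\begin{proof}
Fix $j$ and $\delta>0$. Suppose that $d(g',g)\le\delta$ on $\Omega_j$. Suppose also that the cubes meeting $\Omega_j$ have diameter at most $\delta$, cover $\Omega_j$ up to a set of volume at most $\delta$, and satisfy $|[E]_l|\le\delta$. Let $z_j$ solve
$$
-c_m\Delta_{g'}z_j=E\ \text{ in }\Omega_j,\qquad z_j=0\ \text{ on }\partial\Omega_j.
$$
For small $\delta$, the operator $\Delta_{g'}-\Delta$ has small norm from $W^{2,p}(\Omega_j)$ to $L^p(\Omega_j)$. Hence $\|z_j\|_{W^{2,p}}$ is bounded in terms of $g$, $B$ and $j$ only.

We claim that $\|z_j\|_{C^1}\to0$ as $\delta\to0$, uniformly in all the other data. Along any sequence of data with $\delta\to0$, the functions $E$ tend to zero in the sense of distributions on $\Omega_j$. Indeed, they are bounded, their means on the cubes tend to zero, and a test function is almost constant on each cube. A subsequence of the $z_j$ converges weakly in $W^{2,p}$ and strongly in $C^1$. The limit is harmonic and vanishes on $\partial\Omega_j$, so it is zero. This proves the claim.

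The function $z=\sum_j\pi_jz_j$ satisfies
$$
c_m\Delta_{g'}z+E=c_m\sum_j\big(2g'(d\pi_j,dz_j)+z_j\Delta_{g'}\pi_j\big).
$$
By the claim and local finiteness, there are numbers $\delta_j>0$ such that the desired bound holds whenever the conditions above hold on each $\Omega_j$ with $\delta=\delta_j$. A grid with the required diameters and volumes, subordinate to $\mathcal O$, is obtained by filling $K_1$ and each shell $K_{i+1}\setminus K_i$ with finitely many small cubes up to a small volume. Finally, take $\kappa\le\delta_j$ on $\Omega_j$ and $\eps_l=\min\{\delta_j:C_l\cap\Omega_j\ne\emptyset\}$.
\end{proof}

\section{Rearranging a function by diffeomorphisms}\label{sec_rearr}

The definition of visiting is designed so that the values of $\ts$ needed at a point can be brought there by locally finite motions.

\begin{Lemma}\label{lem_cover}
Suppose that $\ts$ visits $(a,b)$. There are a locally finite family $\{Z_j\}$ of relatively compact, connected open sets, points $p_j\in Z_j$, smooth open balls $O_j\Subset Z_j$ covering $M$, and a gauge $q$ such that
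$$
a+2q\le\ts(p_j)\le b-2q\qquad\text{on }O_j.
$$
\end{Lemma}

\begin{proof}
Regard $M$ as a tail of level $0$. For $x\in M$, let $U(x)$ be the smallest tail containing $x$ whose image under $\ts$ meets $(a(x),b(x))$. Since there are finitely many tails of each level, the hypothesis implies that the level of $U(x)$ tends to infinity as $x$ diverges.

Choose $p(x)\in U(x)$ with $a(x)<\ts(p(x))<b(x)$, and a relatively compact, connected open set $Z(x)\subset U(x)$ containing $x$ and $p(x)$. Choose a ball $O(x)\Subset Z(x)$ around $x$ on whose closure $a<\ts(p(x))<b$. Cover $K_1$ and each closed shell by finitely many $O(x)$ with $x$ in that set. The corresponding sets $Z(x)$ form a locally finite family, because the levels of the tails $U(x)$ diverge. The existence of $q$ follows from local finiteness.
\end{proof}

Let $\{Z_j\}$ be any locally finite family of relatively compact, connected open sets, and let $p_j\in Z_j$. Call a diffeomorphism $\psi$ \emph{short} if, for each $x$, either $\psi(x)=x$ or some $Z_j$ contains both $x$ and $\psi(x)$. By local finiteness, there is a gauge $B_0$ such that
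\begin{equation}\label{short}
|\ts\circ\phi|\le B_0\quad\text{whenever $\phi$ is a composition of at most three short maps.}
\end{equation}

\begin{Lemma}\label{lem_move}
Let $\{D_n\}$ be a locally finite family of pairwise disjoint smooth closed balls with $D_n\subset Z_{j(n)}$, and let $\eps_n>0$. There is a composition $\phi$ of two short diffeomorphisms such that $|\ts\circ\phi-\ts(p_{j(n)})|\le\eps_n$ on $D_n$ for each $n$.
\end{Lemma}

\begin{proof}
Each $Z_j$ meets finitely many balls. Pick interior points $x_n\in D_n$, and points $x_n'\in Z_{j(n)}$ with $|\ts(x_n')-\ts(p_{j(n)})|<\eps_n$, all distinct. Since $m\ge3$, we can join $x_n$ to $x_n'$ by pairwise disjoint embedded arcs in $Z_{j(n)}$. These arcs form a locally finite family. Hence there is a short diffeomorphism $\psi_1$, supported in disjoint neighbourhoods of the arcs, with $\psi_1(x_n)=x_n'$.

Let $\psi_2$ be a short diffeomorphism, supported in disjoint neighbourhoods of the balls, that squeezes each $D_n$ into a sufficiently small neighbourhood of $x_n$. Then $\phi=\psi_1\circ\psi_2$ has the required property.
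\end{proof}

\begin{Proposition}\label{prop_rearr}
Suppose that $\ts$ visits $(a,b)$. There exist gauges $q,B_0$ and a measurable function $k$, with $|k|\le B_0$ and $a+2q\le k\le b-2q$, having the following property. For any locally finite family of compact sets $C_l$ and any numbers $\eps_l>0$, there is a diffeomorphism $\phi$ such that
$$
|\ts\circ\phi|\le B_0,\qquad\int_{C_l}|\ts\circ\phi-k|\le\eps_l\quad\text{for all }l.
$$
\end{Proposition}

\begin{proof}
Take the data of Lemma \ref{lem_cover} and set $k=\ts(p_j)$ on $O_j\setminus\bigcup_{i<j}O_i$. Let $B_0\ge|k|$ satisfy \eqref{short}. Fill the interior of each set $O_j\setminus\bigcup_{i<j}O_i$ with finitely many disjoint closed balls, up to a small volume, and apply Lemma \ref{lem_move}. Since $B_0$ does not depend on the balls, the integrals can be made as small as required.
\end{proof}

\section{Proofs of Theorems \ref{teo_onesided} and \ref{teo_twosided}}\label{sec_proofs}

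Both theorems follow from the next statement, which turns control of mean values into an exact solution.

\begin{Proposition}\label{prop_feedback}
Let $q,B,\eps$ be gauges and let $\mathcal O$ be an open cover of $M$. There exist a gauge $\kappa$, a grid $\{C_l\}$ subordinate to $\mathcal O$ and numbers $\eps_l>0$ with the following property. Set
$$
\mathcal T=\big\{t=(t_l):|t_l|\le[q]_l\ \text{ for all }l\big\},
$$
with the product topology. Let $g_t$ be smooth metrics with scalar curvatures $s_t$, and let $k_t$ be smooth functions, both depending continuously on $t\in\mathcal T$ in the $C^\infty_\loc$ topology. Suppose that, for all $t$ and $l$,
\begin{equation}\label{control}
d(g_t,g)\le\kappa,\qquad|s_t|,|k_t|\le B,\qquad\big|[s_t-k_t]_l-t_l\big|\le\eps_l.
\end{equation}
Then there are $t\in\mathcal T$ and a smooth $u>0$ with $|u-1|\le\eps$ such that $u^{\frac4{m-2}}g_t$ has scalar curvature $k_t$.
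\end{Proposition}

\begin{proof}
We may assume $B\ge q$. By Lemma \ref{lem_small}, there is a smooth function $0<\eta\le\min\{\eps,\frac12\}$ such that
\begin{align}
c_m|\Delta_{g'}\eta|&\le q/4&&\text{whenever }d(g',g)\le\tfrac12,\label{eta1}\\
B\big(|(1+w)^\sigma-(1+w)|+2|w|\big)&\le q/8&&\text{whenever }|w|\le\eta.\label{eta2}
\end{align}
Set
$$
\Lambda=\frac q\eta,\qquad\theta=\min\Big\{\frac\eta2,\ \frac q{4(1+\Lambda)}\Big\}.
$$
Let $\kappa$, $\{C_l\}$ and $\eps_l$ be given by Lemma \ref{lem_corrector} for the gauges $3B$ and $\theta$.

To each $w\in C^0(M)$ with $|w|\le\eta$ we associate $t=t(w)\in\mathcal T$, defined by $t_l=[\Lambda w]_l$, and the functions
$$
E_w=\Lambda w-(s_t-k_t),\qquad F_w=k_t\big((1+w)^\sigma-(1+w)\big)-(s_t-k_t)w.
$$
By \eqref{control} and \eqref{eta2},
$$
|E_w|\le3B,\qquad\big|[E_w]_l\big|\le\eps_l,\qquad|F_w|\le q/8.
$$
Consider the linear equation
\begin{equation}\label{linear}
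-c_m\Delta_{g_t}v+\Lambda v=E_w+F_w.
\end{equation}
It holds with $v=w$ if and only if $u=1+w$ solves $-c_m\Delta_{g_t}u+s_tu=k_tu^\sigma$.

Let $z$ be given by Lemma \ref{lem_corrector} for $g_t$ and $E_w$. By \eqref{eta1},
$$
(-c_m\Delta_{g_t}+\Lambda)\Big(z+\frac\eta2\Big)\ge E_w-(1+\Lambda)\theta-\frac q8+\frac q2\ge E_w+\frac q8 .
$$
Thus $z+\eta/2$ is a supersolution of \eqref{linear}, and in the same way $z-\eta/2$ is a subsolution. Hence \eqref{linear} has a solution $v$ with $|v|\le\eta$.

Any such solution satisfies $c_m|\Delta_{g_t}v|\le5B$. The metrics $g_t$ form a compact family, since $\mathcal T$ is compact. Interior estimates therefore give a gauge $G$, independent of $w$, with $|\nabla v|\le G$. The set
$$
\mathcal C=\{w\text{ locally Lipschitz}:\ |w|\le\eta,\ |\nabla w|\le G\}
$$
is convex, and is compact for locally uniform convergence.

For $w\in\mathcal C$, let $\Phi(w)$ be the set of distributional solutions $v\in\mathcal C$ of \eqref{linear}. It is non-empty and convex. The graph of $\Phi$ is closed, because $g_{t(w)}$, $E_w$ and $F_w$ depend continuously on $w$. By the theorem of Fan and Glicksberg \cite{Fan}, a set-valued self-map of a compact convex subset of a locally convex space has a fixed point if it has closed graph and non-empty convex values. So there is $w\in\Phi(w)$. The function $u=1+w\ge\frac12$ solves the Yamabe equation for the smooth data $g_t,k_t$, and is smooth by elliptic regularity.
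\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_twosided}]
Apply Lemma \ref{lem_cover} to $(-\infty,s)$ and to $(s,+\infty)$. We get data $Z_j^\pm,p_j^\pm,O_j^\pm$ and a gauge $q$ such that
$$
\ts(p_j^-)\le s-2q\ \text{ on }O_j^-,\qquad\ts(p_j^+)\ge s+2q\ \text{ on }O_j^+.
$$
Let $B_0$ satisfy \eqref{short} for the union of the two families $\{Z_j^\pm\}$. Apply Proposition \ref{prop_feedback} with $B=B_0+|s|$ and $\mathcal O=\{O_i^-\cap O_j^+\}$. We shall take $g_t=g$ and $k_t=\ts\circ\phi_t$.

Fix a cube $C_l\subset O_i^-\cap O_j^+$, and write $k_l^-=\ts(p_i^-)$, $k_l^+=\ts(p_j^+)$. Define $\lambda=\lambda_l(t)$ by
\begin{equation}\label{mix}
\lambda k_l^-+(1-\lambda)k_l^+=[s]_l-t_l.
\end{equation}
Since $|t_l|\le[q]_l$, the number $\lambda$ stays in a compact interval $I_l\subset(0,1)$.

Choose coordinates $(x^1,x')\in[0,1]\times[0,1]^{m-1}$ on $C_l$ such that $\{x^1\le\lambda\}$ has the fraction $\lambda$ of the volume of $C_l$, for each $\lambda$. Let $h_\lambda$, $\lambda\in I_l$, be a smooth family of diffeomorphisms of $[0,1]$, equal to the identity near the endpoints, with $h_\lambda(\lambda)=\frac12$. Let $0\le\zeta_l\le1$ be a cut-off function of $x'$ with compact support in $(0,1)^{m-1}$. Set
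$$
\psi_t(x^1,x')=\big(x^1+\zeta_l(x')(h_{\lambda_l(t)}(x^1)-x^1),\ x'\big)\qquad\text{on }C_l,
$$
and let $\psi_t$ be the identity outside the cubes. This is a short diffeomorphism depending continuously on $t$.

Take closed balls $D_l^-$ and $D_l^+$ in the interiors of the half-cubes $\{x^1\le\frac12\}$ and $\{x^1\ge\frac12\}$. If $\zeta_l=1$ on most of its domain and the balls almost fill the half-cubes, then $\psi_t$ maps $\{x^1<\lambda\}$ into $D_l^-$ and $\{x^1>\lambda\}$ into $D_l^+$, except for a set whose volume is as small as we wish. This holds uniformly for $\lambda\in I_l$.

By Lemma \ref{lem_move} there is $\phi$ such that $\ts\circ\phi$ is as close as we wish to $k_l^\pm$ on $D_l^\pm$. Set $\phi_t=\phi\circ\psi_t$. Then $|k_t|\le B_0$ by \eqref{short}, regardless of the choices just made. We can thus make these choices so that $[k_t]_l$ is within $\eps_l$ of the left-hand side of \eqref{mix}. This is \eqref{control}, and Proposition \ref{prop_feedback} gives the conclusion.
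\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_onesided}]
We first describe the oscillation. On each $\overline\Omega_j$ fix a smooth function $\xi=\xi_j$ without critical points, and orthonormal $1$-forms $e^1,e^2$ orthogonal to $d\xi$; this uses $m\ge3$. The tensor
$$
\tau=\tau_j=2|d\xi|^{-1}(e^1\otimes e^1-e^2\otimes e^2)
$$
is trace-free, and $\tau(\nabla\xi,\cdot)=0$. For $\alpha\in C^\infty_c(\Omega_j)$ and large $n$, let $h=n^{-1}\alpha\sin(n\xi)\,\tau$. We claim that
\begin{equation}\label{osc}
\begin{gathered}
d(g+h,g)=O(1/n),\\
s_{g+h}=s-\alpha^2+7\alpha^2\cos(2n\xi)-\alpha\langle\tau,\nabla^2\xi\rangle\cos(n\xi)+O(1/n),
\end{gathered}
\end{equation}
uniformly for $\alpha$ in a bounded subset of $C^2$.

We have $|h|=O(1/n)$, $|\nabla h|=O(1)$ and $|\nabla^2h|=O(n)$. Moreover $\operatorname{tr}h=0$ and $\diver h=n^{-1}\sin(n\xi)\diver(\alpha\tau)$. The vector field $X$ in the definition of $d$ is $-\diver h+\frac12\nabla\operatorname{tr}h+O(|h||\nabla h|)$, which gives the first line of \eqref{osc}. Next,
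$$
s_{g+h}=s+\diver\diver h-\Delta\operatorname{tr}h-\langle\Ric,h\rangle+\mathcal B(h)+O(1/n),
$$
where $\mathcal B(h)$ is a universal combination of contractions of $h\otimes\nabla^2h$ and $\nabla h\otimes\nabla h$. Differentiating $\tau(\nabla\xi,\cdot)=0$, we find
$$
\diver\diver h=-\alpha\langle\tau,\nabla^2\xi\rangle\cos(n\xi)+O(1/n).
$$
Up to $O(1/n)$, the term $\mathcal B(h)$ only involves derivatives of $\sin(n\xi)$. It can therefore be computed on a flat background with constant $\alpha$, $\tau$ and $d\xi$. For $y=y(\xi)$, the metric
$$
d\xi^2+(1+y)\,dx_1^2+(1-y)\,dx_2^2+dx_3^2+\dots+dx_{m-1}^2
$$
has scalar curvature $2yy''+\frac32(y')^2$, up to terms of higher order in $y$. With $y=2\alpha n^{-1}\sin(n\xi)$, this equals $\alpha^2(6\cos^2(n\xi)-8\sin^2(n\xi))=\alpha^2(7\cos(2n\xi)-1)$. The claim follows.

Let $q,B_0,k$ be given by Proposition \ref{prop_rearr} for $(-\infty,s)$, so that $k\le s-2q$. Set $A_j=\sup_{\Omega_j}(|s|+B_0+q)$, and choose a gauge $B\ge B_0+|s|$ with
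$$
B\ge|s|+16A_j+\sqrt{2A_j}\,\big|\langle\tau_j,\nabla^2\xi_j\rangle\big|+1\qquad\text{on each }\Omega_j.
$$
Apply Proposition \ref{prop_feedback} with $q$, $B$, a small gauge $\eps'$ and $\mathcal O=\{\Omega_j\}$. By Proposition \ref{prop_rearr} there is $\phi$ with $|\ts\circ\phi|\le B_0$ and $|[\ts\circ\phi-k]_l|\le\eps_l/2$ for all $l$. We take $k_t=\ts\circ\phi$ for every $t$.

Fix a cube $C_l\subset\Omega_j$, and a smooth $\chi_l$ supported in its interior with $\chi_l^2\le2$ and $[\chi_l^2]_l=1$. For $t\in\mathcal T$ we have $0<[q]_l\le[s-k]_l-t_l\le A_j$. Define
$$
\alpha=\chi_l\sqrt{[s-k]_l-t_l},\qquad g_t=g+n_l^{-1}\alpha\sin(n_l\xi_j)\,\tau_j\quad\text{on }C_l,
$$
and $g_t=g$ outside the cubes. By \eqref{osc} and the Riemann--Lebesgue lemma,
$$
[s_t]_l\longrightarrow[s]_l-[\alpha^2]_l=[k]_l+t_l\qquad\text{as }n_l\to\infty,
$$
uniformly in $t_l$. Hence, if each $n_l$ is large enough, \eqref{control} holds and $|g_t-g|\le\eps'$. Proposition \ref{prop_feedback} gives a metric $\widetilde g=u^{\frac4{m-2}}g_t$ with scalar curvature $\ts\circ\phi$. It satisfies $|\widetilde g-g|\le\eps$ if $\eps'$ was chosen small.
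\end{proof}

When the relevant values of $\ts$ are negative, no parameters are needed. The next result also covers functions that are constant near an end.

\begin{Proposition}\label{prop_negative}
Suppose that $s<0$ and that $\ts\in C^\infty(M)$ visits $(s,0)$. There are a diffeomorphism $\phi$ and a smooth $u\ge\frac12$ such that $u^{\frac4{m-2}}g$ has scalar curvature $\ts\circ\phi$.
\end{Proposition}

\begin{proof}
Let $q,B_0,k$ be given by Proposition \ref{prop_rearr}, so that $s+2q\le k\le-2q$. Write $g_-=g$ and $s_-=s$. By Lemma \ref{lem_small} there is $g_+=u_+^{\frac4{m-2}}g$ with $u_+\ge3$ and scalar curvature $|s_+|\le q$.

Apply Lemma \ref{lem_corrector} to each of $g_\pm$, with $B=2B_0$ and a gauge $\theta\le\frac12$. Choose $\phi$ so that $E=\ts\circ\phi-k$ has the required small means on both grids, and let $z_\pm$ be the resulting functions. Then $v_\pm=1+z_\pm$ satisfy
$$
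\big|-c_m\Delta_{g_\pm}v_\pm+s_\pm v_\pm-(\ts\circ\phi)v_\pm^\sigma-(s_\pm-k)\big|\le C(m)(1+|s_\pm|+B_0)\,\theta .
$$
We choose $\theta$ at the outset so that the right-hand side is at most $q$. Since $s_--k\le-2q$, the function $v_-$ is a subsolution of \eqref{yamabe} for the curvature $\ts\circ\phi$. Since $s_+-k\ge q$, conformal covariance shows that $u_+v_+$ is a supersolution. As $\frac12\le v_-\le\frac32\le u_+v_+$, there is a solution between them, and it is smooth.
\end{proof}

\section{Proofs of the geometric results, and final remarks}\label{sec_geom}

\begin{proof}[Proof of Theorem \ref{teo_main}]
We modify the given complete metric, keeping the names $g$ and $s$, until $\ts$ visits $(-\infty,s)$. Theorem \ref{teo_onesided} with $\eps=\frac12$ then gives a complete metric with scalar curvature $\ts\circ\phi$, and its push-forward by $\phi$ solves (A).

Let $\{V_i'\}$ be the maximal tails on which both $\ts$ and the original $s$ have positive infimum. If $\ts$ is somewhere negative, let $\{V_i\}$ be the maximal tails on which both are non-negative. If $\ts\ge0$, let $\{V_i\}$ consist of $M$ alone. Each family is locally finite, its members have disjoint closures, and each $V_i'$ lies in some $V_j$. By $i)$ and $ii)$, each end in $\mathcal N(\ts)$ has a tail contained in some $V_i$, and each end in $\mathcal P(\ts)$ has a tail contained in some $V_i'$.

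\smallskip
\noindent\emph{Step 1: growth on the tails $V_i'$.} Apply Proposition \ref{prop_growth} in each $V_i'$, leaving the metric unchanged within distance $1$ of $\partial V_i'$. The result is complete. Indeed, a divergent curve of finite length would have a final portion of length less than $1$. That portion would either stay in one $V_i'$ or avoid the modified region, and both cases are impossible. Now $s\to+\infty$ at infinity in each $V_i'$, and still $s\ge0$ on each $V_i$.

\smallskip
\noindent\emph{Step 2: strict positivity on the sets $V_i$.} The operator $L=-c_m\Delta+s$ has a minimal positive Green function on $V_i$. This is because $s\ge0$ on $V_i$, and either $V_i$ has non-empty boundary or, by $iii)$, $s\not\equiv0$; see for instance \cite[Section 4]{BMR}. Green potentials of non-negative functions in $C^\infty_c(V_i)$ are bounded, since constants are supersolutions. Summing such potentials with small coefficients, we get a smooth $v_i$ on $V_i$ with $0\le v_i\le1$ and $Lv_i>0$.

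Let $0\le\chi_i\le1$ vanish near $\partial V_i$ and equal $1$ outside a compact subset of $\overline V_i$. If $V_i=M$, take $\chi_i\equiv1$. Change the metric by the factor $u^{\frac4{m-2}}$, where $u=1+\sum_i\chi_iv_i\in[1,2]$. Where $\chi_i\equiv1$, the new scalar curvature is $u^{-\sigma}(s+Lv_i)>2^{-\sigma}s$. So completeness and the growth from Step 1 persist, and now $s>0$ on each $V_i$ outside a compact set. If $\ts\ge0$, then $s>0$ on all of $M$.

\smallskip
\noindent\emph{Step 3: the negative part of $s$.} This step is needed only when $\inf_M\ts<0$. Take a locally finite partition of unity $\{\pi_j'\}$ whose members have compactly supported gradients and are of two kinds. Each one either equals $1$ on a single $\overline V_i$ and has support differing from $\overline V_i$ by a relatively compact set, or has compact support disjoint from all the $\overline V_i$. Replace $g$ by $y^{-2}g$, where $y=\sum_j\eps_j\pi_j'\le1$.

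On each $V_i$ this multiplies the metric by a constant, and the negative part of $s$ has compact support in $\overline V_i$. Outside the sets $V_i$ we use \eqref{ycurv}. For small $\eps_j$, the new metric is complete, $s>\inf_M\ts$ on $M$, and the negative part of $s$ tends to zero at infinity. The properties from Steps 1 and 2 persist.

\smallskip
\noindent\emph{Step 4: $\ts$ visits $(-\infty,s)$.} Let $U$ be a tail and $\mu=\inf_U\ts$. We show that $s>\mu$ on $U$ outside a compact set. If $\mu<0$, this follows from Step 3.

If $\mu=0$, all ends having $U$ as a tail belong to $\mathcal N(\ts)$. By K\"onig's lemma, there is a level at which every tail inside $U$ lies in some $V_i$. So finitely many $V_i$ cover $U$ outside a compact set, and Step 2 applies. If $\mu>0$, the same argument with the sets $V_i'$ shows that $s\to+\infty$ at infinity in $U$.

It remains to get $s>\inf_M\ts$ on $M$. If the infimum is negative or zero, this holds by Step 3 or Step 2. If it is positive, then $s>0$ and $s\to+\infty$, so $\inf_Ms>0$. It then suffices to multiply the metric by a small constant.
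\end{proof}

\begin{proof}[Proofs of Corollaries \ref{cor_oneend} and \ref{cor_all}]
If $M$ has one end and $\ts$ is negative outside each compact set at some point, then $\mathcal N(\ts)=\emptyset$. Any complete metric then satisfies the hypotheses of Theorem \ref{teo_main}. In each row of the table, sufficiency follows from the same theorem, the Ricci-flat case being trivial.

Necessity is clear in the first two rows, after scaling. In the third and fourth, apply Theorem \ref{teo_main} with $\ts$ in the role of $s$, to a positive function tending to zero and to the constant $1$, respectively. In the last row use Kazdan's theorem \cite{Kazdan}: a manifold with a complete scalar-flat metric that is not Ricci-flat has a complete metric of positive scalar curvature.

Finally, if $s\ge1$, then $i)$, $ii)$ and $iii)$ hold for every $\ts$. This proves Corollary \ref{cor_all}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_conformal}]
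$(I)$ We may assume $g$ complete. By Greene and Wu \cite{GW}, $M$ has a smooth proper function $\rho\ge0$ with $\Delta\rho>0$. Choose a smooth, convex, increasing $\chi\ge0$ with $c_m\chi'(\rho)\Delta\rho>s$. Then $u=e^{\chi(\rho)}\ge1$ satisfies $-c_m\Delta u+su<0$. So we may also assume $s<0$.

For each tail $U$, the set $\ts(U)$ is an interval containing all negative numbers close to $0$. Hence $\ts$ visits $(s,0)$, and Proposition \ref{prop_negative} gives a complete solution.

$(II)$ In both cases, after multiplying $g$ by a large constant, $\ts$ visits $(-\infty,s)$ and $(s,+\infty)$. Apply Theorem \ref{teo_twosided} with $\eps=\frac12$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_hyp}]
Let $g$ have sectional curvature $-1$, let $r$ be the distance from a point, and set $y=A+\log\cosh r$ with $A>2$. Then $\Delta y\le m$. By \eqref{ycurv}, the complete metric $y^{-2}g$ has scalar curvature
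$$
s'\le-m(m-1)\,y\,(y-2).
$$
Suppose that $\ts$ is negative somewhere outside each compact set. Since $s'\to-\infty$, the function $\ts$ visits $(s',0)$ when $A$ is large. Proposition \ref{prop_negative} then solves (B).

Conversely, suppose that $\ts\ge0$ outside a compact set, so that the same holds for $\ts\circ\phi$. Write a conformal metric with this curvature as $u^{\frac4{m-2}}|dx|^2$ on the unit ball. Then $u$ is superharmonic near the boundary. Adding the Newtonian potential of a suitable non-negative test function, we get a positive superharmonic function on the ball that lies above $u$. By Littlewood's theorem \cite[Section 4.6]{AG}, such a function has a finite limit along almost every radius. Those radii have finite length, so the metric is incomplete.
\end{proof}

\begin{Remark}\label{rem_sharp}
Let $M=\R^m$. If the first inequality in Theorem \ref{teo_conformal} $(I)$ fails on some tail, then (B) has no solution in the hyperbolic class, by Corollary \ref{cor_hyp}. If the second fails, then (B) has no solution in the Euclidean class. Indeed, a solution would satisfy $\Delta u\ge cu^\sigma$ near infinity, with $c>0$. The Keller--Osserman estimate gives $u\to0$, the maximum principle gives $u\le C|x|^{2-m}$, and rays have finite length.
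\end{Remark}

\begin{Remark}
The diffeomorphism cannot be dropped from Corollary \ref{cor_hyp}. There are negative functions on $\HH^m$, tending to $-\infty$ fast enough, for which \eqref{yamabe} has no positive solution; see the discussion in \cite[Section 1]{BMR}. Thus the growth restrictions known for (C) come from the position of the values of $\ts$ relative to $g$, and not from the values themselves.
\end{Remark}

For functions that are non-negative near an end, Theorem \ref{teo_twosided} gives a sufficient condition for (B), but we have no classification. The simplest case is the following.

\begin{Question}
Let $\ts\in C^\infty(\R^m)$ be non-constant and non-negative outside a compact set. Is (B) always solvable in the Euclidean conformal class?
\end{Question}

\section*{Appendix: changing scale across a band}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

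Proposition \ref{prop_growth} follows by repeated use of the next lemma. Its point is that no bound on the geometry of the band is required.

\begin{BandLemma}
Let $(Y,g)$ be a compact manifold with boundary, of dimension $m\ge3$, with $s\ge1$. Let $\rho:Y\to[-90,90]$ be smooth, with $|\nabla\rho|\le1$ on $Y$ and $|\rho|=90$ on $\partial Y$. Then $Y$ has a metric with scalar curvature at least $\frac12$ that equals $g$ near $\{\rho=-90\}$ and $g/4$ near $\{\rho=90\}$.
\end{BandLemma}

\begin{proof}
Extend $g$ to a smooth metric on the double $N$ of $Y$, and extend $\rho$ by reflection. Smooth functions of $\rho$ that are constant near $\pm90$ are smooth on $N$.

\smallskip
\noindent\emph{Step 1: the metric associated with a function.} For $f\in C^\infty(N)$, set
$$
W=\sqrt{1+|\nabla f|^2},\qquad\Theta=\frac1W,\qquad H=H(f)=\diver\frac{\nabla f}W,\qquad\hat g=g+df^2.
$$
Then $\hat g$ is the metric of the graph of $f$ in $N\times\R$, and $H$ is its mean curvature. Let $\nu$ be the upward normal, $\mathrm{II}$ the second fundamental form, and $\Ric$ the Ricci tensor of $N\times\R$. We have $\hat\Delta f=H\Theta$. The Jacobi equation for the Killing field $\partial_t$ and the Gauss equation give
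\begin{gather}
\frac{\hat\Delta\Theta}\Theta=-|\mathrm{II}|^2-\Ric(\nu,\nu)-\frac{\langle\nabla H,\nabla f\rangle}W,\label{jacobi}\\
\hat s=s-2\Ric(\nu,\nu)+H^2-|\mathrm{II}|^2.\label{gauss}
\end{gather}

Fix $T\ge1$ and a smooth non-increasing $\varphi$ with $\varphi=0$ on $(-\infty,-T]$ and $\varphi=-\frac{m-2}2\log2$ on $[T,\infty)$. For $T$ large we can require
$$
c_m|\varphi''|+\big(2c_m+\tfrac12c_m^2\big)(\varphi')^2\le\tfrac14 .
$$
Let $\gamma=2/c_m<\frac12$, and define
$$
u=\Theta^\gamma e^{\varphi(f)}\le1,\qquad g_f=u^{\frac4{m-2}}\hat g.
$$
The scalar curvature $s_f$ of $g_f$ satisfies
$$
u^{\sigma-1}s_f=\hat s-2\frac{\hat\Delta\Theta}\Theta+2|\hat\nabla\log\Theta|^2-c_m\hat\Delta\varphi(f)-c_m\big|\gamma\hat\nabla\log\Theta+\hat\nabla\varphi(f)\big|^2,
$$
with norms taken in $\hat g$. Now $2c_m\gamma^2<2$, $|\hat\nabla f|\le1$, and $c_m|\varphi'H|\le\frac12H^2+\frac12c_m^2(\varphi')^2$. Using \eqref{jacobi} and \eqref{gauss}, we obtain on $Y$
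\begin{equation}\label{sf}
u^{\sigma-1}s_f\ge\frac34+\frac12H^2+2\frac{\langle\nabla H,\nabla f\rangle}W.
\end{equation}

\noindent\emph{Step 2: the choice of $f$.} Let $0\le\zeta_\pm\le1$ be smooth functions of $\rho$, with $\zeta_\pm=0$ where $\pm\rho\ge89$ and $\zeta_\pm=1$ where $\pm\rho\le88$. Set $\psi_\pm=T-(2T+1)\zeta_\pm$, and fix a constant $C_0>1+\max|H(\psi_\pm)|$.

Let $\omega$ be a smooth odd function with $0\le\omega'\le1$, $\omega(y)=y$ for $|y|\le C_0-1$, and $\omega(y)=C_0$ for $y\ge C_0+1$. Define $h=\omega(\tan(\rho/56))$ where $|\rho|<28\pi$, and $h=\pm C_0$ where $\pm\rho\ge28\pi$. Note that $28\pi<88$. Since $|y|\le|\omega(y)|+1$ wherever $\omega'(y)\ne0$, we have
\begin{equation}\label{gradh}
2|\nabla h|\le\frac{3+2h^2}{28}\qquad\text{on }Y.
\end{equation}

For large $\Lambda\ge C_0$, let $\beta$ be a smooth odd function with $\beta'\ge1/(2T)$ and $\beta(t)=1+\Lambda(t-T)$ for $t\ge T$. We solve
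\begin{equation}\label{capillary}
H(f)=\beta(f)-h\qquad\text{on }N
\end{equation}
by the continuity method, replacing $h$ by $\lambda h$ with $0\le\lambda\le1$. The linearization is invertible because $\beta'>0$. The maximum principle gives $|f|\le t_\Lambda$, where $t_\Lambda=\beta^{-1}(C_0)\le T+1$. At a minimum point of $\Theta$, \eqref{jacobi} gives
$$
\frac{|\nabla f|^2}{2TW}\le\max|\Ric|+\max|\nabla h|.
$$
So $|\nabla f|$ is bounded \emph{independently of $\Lambda$}. Higher estimates follow from \cite[Theorem 13.1]{GT} and Schauder theory, and \eqref{capillary} has a smooth solution.

We check that $s_f\ge\frac12$ on $Y$ for large $\Lambda$. We have $\nabla H=\beta'(f)\nabla f-\nabla h$. Where $|f|\le T$ we have $|h|\le|H|+1$, so \eqref{gradh} gives
$$
2\frac{\langle\nabla H,\nabla f\rangle}W\ge-2|\nabla h|\ge-\frac14-\frac{H^2}7 .
$$
Where $|f|\ge T$ we have $\beta'(f)=\Lambda$, and so
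$$
2\frac{\langle\nabla H,\nabla f\rangle}W\ge2\Lambda\frac{|\nabla f|^2}{W^2}-2|\nabla h|\frac{|\nabla f|}W\ge-\frac{|\nabla h|^2}{2\Lambda}\ge-\frac14 .
$$
In both cases \eqref{sf} and $u\le1$ yield $s_f\ge\frac12$.

\smallskip
\noindent\emph{Step 3: $f$ is almost constant near the boundary.} Suppose that $\psi_+-f$ has a positive maximum. Since $f\ge-T-1$, it is attained at a point where $\rho>88$, and there $h=C_0$ and $f<T$. At that point
$$
H(\psi_+)\le H(f)=\beta(f)-C_0<1-C_0,
$$
contradicting the choice of $C_0$. Hence $f\ge T$ on the open set $G=\{\rho>89\}\subset N$.

On $G$, the function $w=t_\Lambda-f$ takes values in $[0,1]$ and solves $H(w)=\Lambda w$. Write this as $a^{ik}\nabla^2_{ik}w=\Lambda w$. By the gradient bound, the coefficients are bounded and uniformly elliptic, independently of $\Lambda$. Given open sets $G'\Subset G''\Subset G$, take a smooth $\zeta\ge0$ vanishing on $G'$ and equal to $1$ on $\partial G''$, and let $C$ bound $|a^{ik}\nabla^2_{ik}\zeta|$. Then $(\zeta+C/\Lambda)\sup_{G''}w$ is a supersolution on $G''$, so that
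$$
\sup_{G'}w\le\frac C\Lambda\sup_{G''}w .
$$
By iteration, $w=O(\Lambda^{-n})$ on compact subsets of $G$, for every $n$.

In particular $H(w)$ is locally bounded, and \cite[Theorem 13.1]{GT} bounds $a^{ik}$ in a H\"older norm, locally and uniformly in $\Lambda$. The Schauder estimates for the linear equation, applied twice, have constants that grow at most polynomially in $\Lambda$. Therefore $w\to0$ in $C^3_\loc(G)$ as $\Lambda\to\infty$.

Replace $f$ on $G$ by $t_\Lambda-\chi w$, where $0\le\chi\le1$ is a fixed function of $\rho$, equal to $1$ for $\rho\le89+\frac13$ and to $0$ for $\rho\ge89+\frac23$. The new function is still at least $T$ on $G$. On $Y\cap\{\rho\ge89+\frac13\}$ the new metric $g_f$ converges to $g/4$ in $C^2$, so its scalar curvature exceeds $\frac12$ for large $\Lambda$. It equals $g/4$ near $\{\rho=90\}$. The same argument, applied to $-f$ with $\psi_-$, makes $f=-t_\Lambda$ and $g_f=g$ near $\{\rho=-90\}$.
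\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_growth}]
After scaling, $s\ge1$ on $U$. Smoothing half the distance from a point gives a smooth proper function $\rho$, bounded below, with $|\nabla\rho|\le1$. Let $r_1$ exceed the values of $\rho$ on $\partial U$ and on the prescribed compact set, and choose $r_{i+1}\ge r_i+180+2^i$. By Sard's theorem we may assume that all $r_i$ and $r_i+180$ are regular values.

Let $g_i$ be the metric given by the Band Lemma on $Y_i=U\cap\{r_i\le\rho\le r_i+180\}$, for the function $\rho-r_i-90$. Define a new metric as
$$
4^{1-i}g_i\ \text{ on }Y_i,\qquad4^{-i}g\ \text{ on }U\cap\{r_i+180\le\rho\le r_{i+1}\},
$$
and as $g$ elsewhere. It is smooth, and its scalar curvature is at least $4^{i-1}/2$ on $U\cap\{r_i\le\rho\le r_{i+1}\}$. A curve crossing the $i$-th region between the bands has length at least $2^{-i}\cdot2^i=1$. Hence the metric is complete.
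\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} D.~H. Armitage, S.~J. Gardiner, \emph{Classical potential theory}, Springer, 2001.

\bibitem{AM} P. Aviles, R. McOwen, \emph{Conformal deformations of complete manifolds with negative curvature}, J. Differential Geom. 21 (1985), 269--281.

\bibitem{BGS} F. Balacheff, T. Gil Moreno de Mora Sard\`a, S. Sabourau, \emph{Complete 3-manifolds of positive scalar curvature with quadratic decay}, arXiv:2407.07198.

\bibitem{BMR} B. Bianchini, L. Mari, M. Rigoli, \emph{Yamabe type equations with a sign-changing nonlinearity, and the prescribed curvature problem}, arXiv:1404.3118.

\bibitem{BK} J. Bland, M. Kalka, \emph{Negative scalar curvature metrics on noncompact manifolds}, Trans. Amer. Math. Soc. 316 (1989), 433--446.

\bibitem{Burnett} G.~A. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. 30 (1989), 90--96.

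\bibitem{CJJ} L. Chen, K. Jin, M. Jovanovic, \emph{Positive scalar curvature on products of noncompact manifolds}, arXiv:2609.30685.

\bibitem{Chen} S. Chen, \emph{Optimal decay constant for complete manifolds of positive scalar curvature with quadratic decay}, Math. Ann. 395 (2026); arXiv:2508.04173.

\bibitem{Fan} K. Fan, \emph{Fixed-point and minimax theorems in locally convex topological linear spaces}, Proc. Nat. Acad. Sci. U.S.A. 38 (1952), 121--126.

\bibitem{GT} D. Gilbarg, N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GW} R.~E. Greene, H. Wu, \emph{Embedding of open Riemannian manifolds by harmonic functions}, Ann. Inst. Fourier 25 (1975), 215--235.

\bibitem{Gromov18} M. Gromov, \emph{Metric inequalities with scalar curvature}, Geom. Funct. Anal. 28 (2018), 645--726.

\bibitem{Gromov4} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.

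\bibitem{GL} M. Gromov, H.~B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983), 83--196.

\bibitem{Jin} Z. Jin, \emph{Prescribing scalar curvatures on the conformal classes of complete metrics with negative curvature}, Trans. Amer. Math. Soc. 340 (1993), 785--810.

\bibitem{Kazdan} J.~L. Kazdan, \emph{Deformation to positive scalar curvature on complete manifolds}, Math. Ann. 261 (1982), 227--234.

\bibitem{KW1} J.~L. Kazdan, F.~W. Warner, \emph{Curvature functions for open 2-manifolds}, Ann. of Math. 99 (1974), 203--219.

\bibitem{KW2} J.~L. Kazdan, F.~W. Warner, \emph{Scalar curvature and conformal deformation of Riemannian structure}, J. Differential Geom. 10 (1975), 113--134.

\bibitem{KW3} J.~L. Kazdan, F.~W. Warner, \emph{Existence and conformal deformation of metrics with prescribed Gaussian and scalar curvatures}, Ann. of Math. 101 (1975), 317--331.

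\bibitem{Leung} M.~C. Leung, \emph{Conformal deformation of warped products and scalar curvature functions on open manifolds}, arXiv:dg-ga/9604001.

\bibitem{Lohkamp} J. Lohkamp, \emph{Scalar curvature and hammocks}, Math. Ann. 313 (1999), 385--407.

\bibitem{Ni} W.-M. Ni, \emph{On the elliptic equation $\Delta u+K(x)u^{(n+2)/(n-2)}=0$, its generalizations, and applications in geometry}, Indiana Univ. Math. J. 31 (1982), 493--529.

\bibitem{RRV} A. Ratto, M. Rigoli, L. V\'eron, \emph{Scalar curvature and conformal deformation of hyperbolic space}, J. Funct. Anal. 121 (1994), 15--77.

\bibitem{SY} R. Schoen, S.-T. Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. 79 (1981), 231--260.

\bibitem{Wang} J. Wang, \emph{Topology of complete 3-manifolds with uniformly positive scalar curvature}, Trans. Amer. Math. Soc. 378 (2025).

\bibitem{WZ1} Z. Wang, J. Zhu, \emph{Quadratic scalar curvature decay and uniform positivity in dimensions four through seven}, arXiv:2609.03676.

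\bibitem{WZ2} Z. Wang, J. Zhu, \emph{Uniform positive scalar curvature from supercritical quadratic decay}, arXiv:2610.05933.

\bibitem{Zeidler} R. Zeidler, \emph{Band width estimates via the Dirac operator}, J. Differential Geom. 122 (2022), 155--183.

\end{thebibliography}

\end{document}
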